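# Baxter's Q-functions and finite-gap quantization for quantum $gl(K)$ spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the low-lying spectrum of the twisted rational $gl(K)$ spin chain is that of a quantized classical finite-gap system. For every length $L$, the eigenstates with energy below $\varepsilon/L$ are labelled, without omissions or repetitions, by occupation numbers of magnon modes, which may be of order $L$. The nested Bethe roots form stacks, and $L$ times the energy equals the classical Hamiltonian of the filling fractions up to a uniform error $O(L^{-1/2})$. The same holds for the periodic Heisenberg ferromagnet. For a generic twist and eigenstates of arbitrary energy, we show that the macroscopic roots of all $2^K$ Q-functions condense on analytic arcs and solve the finite-gap equations of a classical monodromy matrix. No hypothesis on the position of the roots is used.

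## 1 Introduction

The transfer matrices of a rational spin chain behave in many respects like characters. They obey similar determinant identities, and both they and the full family of Baxter operators can be generated from the characters of the twist [1, 2]. In one regime this analogy is expected to become an equality. When the length $L$ is large and the spectral parameter is of order $L$, the transfer matrices should become characters of the monodromy matrix of a classical field. The Q-functions should then be governed by its spectral curve.

This picture goes back to Sutherland [3], who found states of the ferromagnet with $O(L)$ magnons and energy $O(1/L)$; see also [4, 5]. Kazakov, Marshakov, Minahan and Zarembo [6] described such states by the finite-gap equations of the Landau–Lifshitz model. The description was extended to higher rank in [7], where roots of different nesting levels bind into stacks, and to twisted chains in [8]. It underlies the comparison of long operators of $\mathcal N=4$ Yang–Mills theory with classical strings.

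These derivations assume that the Bethe roots lie on smooth complex contours. They leave open whether an exact eigenstate with given fillings exists, whether it is unique, and whether other low-lying states occur. The first question was studied in [9] through classical curves and numerical solutions. The rigorous results known to us concern other matters. The completeness theorems [10, 11] are algebraic and do not locate the roots. Condensation was proved in [12] for real roots. Rigorous spin wave theory in one dimension deals with the free energy [13] and with wave packets [14].

In this paper we answer all three questions below the energy $\varepsilon/L$, for every $K$ and every $L$. We also prove the condensation hypothesis, without any restriction on the energy. Our only substantial outside input is the completeness theorem of [10].

Some of the methods have precedents. The Baxter equation was used for the scaling limit in [15, 9], and the study of zeros through subharmonic limits follows [16]. Appendix B is a local form of the complex WKB method for difference equations [17], with an iteration in the manner of Neishtadt [18].

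## 2 Transfer matrices, Q-functions and magnon modes

The quantum space is $(\mathbb C^K)^{\otimes L}$, with $K,L\ge2$. The twist is $g=\mathrm{diag}(x_1,\dots,x_K)$, with pairwise distinct $x_a=e^{i\varphi_a}$, $\varphi_a\in\mathbb R$. The constants $C,c>0$, and those in $O(\cdot)$, depend only on $K$ and $g$.

Let $\pi_k$ be the representation on $\Lambda^k\mathbb C^K$, and put $X_j=\sum_{p,q}\pi_k(e_{pq})\otimes e^{(j)}_{qp}$. This operator is Hermitian, with eigenvalues in $\{1,-k\}$. The commuting transfer matrices are

$$T_k(u)={\rm tr}\;\pi_k(g)\Big(1+\frac{iX_L}{u}\Big)\cdots\Big(1+\frac{iX_1}{u}\Big),\qquad 0\le k\le K. \tag{2.1}$$

We have $T_0=1$ and $T_K=b\det g$, where $b(u)=(1+i/u)^L$. Near $u=0$ one has $T_1/b=\mathsf U\,(1+iuH+O(u^2))$. Here $\mathsf U$ is the unitary twisted shift and

$$H=\sum_{j=1}^{L-1}(1-P_{j,j+1})+(1-g_1P_{1,L}\,g_1^{-1})\ \ge 0 \tag{2.2}$$

is the ferromagnetic Hamiltonian. The isomorphism $\Lambda^{K-k}\simeq(\Lambda^k)^*\otimes\det$ gives

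$$T_k(\bar u-i)^\dagger=T_{K-k}(u)/T_K(u). \tag{2.3}$$

Hence the $T_k$ have an orthogonal basis of joint eigenvectors, which we call eigenstates. We also write $T_k$ for the eigenvalues, and $E$ for the eigenvalue of $H$.

For monic polynomials $Q_1,\dots,Q_K$ of degrees $M_1,\dots,M_K$, and a set $I$ of colours, define

$$Q_I(u)=\frac{\det\big(x_a^{-m}Q_a(u-im)\big)_{a\in I,\ 0\le m<|I|}}{\det\big(x_a^{-m}\big)_{a\in I,\ 0\le m<|I|}} . \tag{2.4}$$

Up to normalization and a change of spectral parameter, these are the eigenvalues of the Q-operators of [2]. Let $\tau f(u)=f(u-i)$ and $\mathcal D=\sum_k(-1)^kT_k(u)\tau^k$.

We use the first main theorem of Mukhin, Tarasov and Varchenko [10] and its corollary, in the following form.

*Replace $u$ by $u-w_j$ in the $j$-th factor of (2.1), the complex numbers $w_j$ being ordered so that $w_j\ne w_l+i$ for $j>l$. Then the subspace of weight $(M_1,\dots,M_K)$ is the regular representation of the algebra of functions on the scheme $\{Q_{1\dots K}=\prod_j(u-w_j)\}$. Under this identification $\mathcal D$ is the operator annihilating all $e^{\varphi_au}Q_a(u+i)$.*

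By (2.3), our eigenstates are therefore in bijection with the solutions of $Q_{1\dots K}=u^L$. Along any nesting path $I_k=\{a_1,\dots,a_k\}$ we have the standard factorization

$$\mathcal D=(1-y_K\tau)\cdots(1-y_1\tau),\qquad y_k=x_{a_k}\frac{Q_{I_k}(u+i)}{Q_{I_k}(u)}\,\frac{Q_{I_{k-1}}(u-i)}{Q_{I_{k-1}}(u)} . \tag{2.5}$$

A *vacuum* is a choice of one colour. After relabelling and rescaling $g$, we take it to be $K$, with $\varphi_K=0$. Put

$$W=Q_{1\dots K-1},\qquad M=\deg W,\qquad y_K=b(u)\,W(u-i)/W(u).$$

By (2.3), the kernel of $\mathcal D$ is stable under $f(u)\mapsto\overline{f(\bar u-i(K+1))}$. So the roots of $W$ are symmetric about the line ${\rm Im}\,u=-1/2$, as in [19]. If $W(0)\ne0$, expanding $T_1/b=\sum_k y_k/b$ at zero gives

$$E=-i\Big[\frac{W'}{W}(-i)-\frac{W'}{W}(0)\Big]=\sum_{W(w)=0}\frac1{w(w+i)} . \tag{2.6}$$

The *modes of colour* $a<K$ are the numbers $\omega\in\varphi_a+2\pi\mathbb Z$. Let $\mathfrak M$ be the set of all modes. Fix $r<1/100$ such that the discs of radius $4r$ around the points of $\mathfrak M\cup\{0\}$ are disjoint. Throughout, $z=L/u$, and

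$$D_\omega(r)=\{u:\ |L/u-\omega|<r\}.$$

This is a disc in the $u$-plane, with radius of order $rL/\omega^2$.

## 3 The quantization rule

We first write the finite-gap equations of [6, 7, 8] in a form that does not mention the cuts. To each mode attach a series $m_\omega(z)=\sum_{k\ge0}m_{\omega,k}(z-\omega)^{-k-1}$. We use the norms

$$\|m_\omega\|=\sum_k|m_{\omega,k}|(2r)^{-k},\qquad \|m\|_\sigma=\sum_\omega|\omega|^\sigma\|m_\omega\|.$$

Define the resolvents and quasi-momenta by

$$G_\omega=m_{\omega,0}\,z-z^2m_\omega,\qquad G_a=\sum_{\omega\text{ of colour }a}G_\omega,\qquad G=\sum_{a<K}G_a,$$

$$p_a=\varphi_a+G_a,\qquad p_K=z-G .$$

For a mode $\omega=\varphi_a+2\pi n$ put $\mathcal X_\omega=p_K-p_a-2\pi n=z-\omega-G-G_a$. The finite-gap equations with filling fractions $\alpha=(\alpha_\omega)$ are

$$m_{\omega,0}=\alpha_\omega,\qquad \mathcal X_\omega^2\ \text{ extends holomorphically to }|z-\omega|<2r . \tag{3.1}$$

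The second condition says that the sheets $a$ and $K$ are exchanged across a cut near $\omega$. The first fixes the period of $p_a\,d(1/z)$ around this cut to be $2\pi i\alpha_\omega$. The classical energy is

$$h(\alpha)=\sum_\omega\frac1{2\pi i}\oint_{|z-\omega|=2r}z^2m_\omega(z)\,dz . \tag{3.2}$$

For non-negative integers $N=(N_\omega)$ put $\eta(N)=L^{-1}\sum_\omega\omega^2N_\omega$.

**Theorem 1.** *There are $\varepsilon_0,\varepsilon_1>0$ such that the following holds for all $L\ge2$.*

*(a) Fix a vacuum and let $\eta(N)\le\varepsilon_0$. There is exactly one eigenstate $\psi_N$ for which each $Q_a$, $a<K$, has $N_\omega$ roots in $D_\omega(r)$ for every mode $\omega$ of colour $a$, and no other roots. For $K\notin I$, its function $Q_I$ has $N_\omega$ roots in $D_\omega(2r)$ for every mode with colour in $I$, and no others.*

*(b) Every eigenstate with $E\le\varepsilon_1/L$ equals $\psi_N$ for exactly one vacuum and one $N$.*

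*(c) For $\sum\omega^2|\alpha_\omega|\le\varepsilon_0$, the equations (3.1) have a unique solution $m(\alpha)$ with $\|m\|_2$ small. It is analytic in $\alpha$. The energy of $\psi_N$ satisfies*

$$L\,E_N=h(N/L)+O\Big(L^{-2}\sum_\omega|\omega|^3N_\omega\Big). \tag{3.3}$$

*The resolvents of its Bethe roots differ from $m(N/L)$ by an error of the same order in the norm $\|\cdot\|_1$.*

An occupied mode has $\omega^2\le\eta L$, so the error in (3.3) is always $O(L^{-1/2})$. It is $O(1/L)$ when the occupied modes belong to a fixed finite set. For large $L$, the number of levels covered by the theorem is between $\exp(cL^{1/3})$ and $\exp(CL^{1/3})$.

For the second result we use the variable $\xi=u/L=1/z$. We put $\mu_{I,L}=L^{-1}\sum_{Q_I(w)=0}\delta_{w/L}$ and $\varphi_I=\sum_{a\in I}\varphi_a$.

**Theorem 2.** *Assume that the products $\prod_{a\in I}x_a$ are distinct for distinct sets $I$ of equal size. Any sequence of eigenstates with $L\to\infty$ has a subsequence with the following properties.*

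*(a) There is a measurable function $\rho$ on $[0,1]$, with values in $K\times K$ density matrices, such that $T_k(L/z)\to{\rm tr}\,\Lambda^k\Omega(z)$ locally uniformly. Here $\Omega(z)=gY(1)$, where $Y'(\sigma)=iz\rho(\sigma)Y(\sigma)$ and $Y(0)=1$.*

*(b) Each $\mu_{I,L}$ converges vaguely to a measure $\mu_I$. There is a discrete subset $B$ of $\mathbb C\setminus\{0\}$ such that, outside $B\cup\{0\}$, the support of $\mu_I$ is a locally finite union of analytic arcs. The rescaled roots accumulate nowhere else outside $B\cup\{0\}$.*

*(c) Put $\mathcal G_I(\xi)=\int(\xi-\xi')^{-1}d\mu_I(\xi')$. Along any nesting path the quasi-momenta $\mathcal P_k=\varphi_{a_k}+\mathcal G_{I_k}-\mathcal G_{I_{k-1}}$ satisfy, off these arcs and $B\cup\{0\}$,*

$$\prod_{k=1}^K\big(\lambda-e^{i\mathcal P_k(\xi)}\big)=\det\big(\lambda-\Omega(1/\xi)\big). \tag{3.4}$$

*(d) Let $e^{ip_j}$ be the local eigenvalues of $\Omega(1/\xi)$, and $p_J=\sum_{j\in J}p_j$. On the two sides of an arc of $\mu_I$, the function $\varphi_I+\mathcal G_I$ equals $p_J+2\pi n$ and $p_{J'}+2\pi n'$, with $|J|=|J'|=|I|$. Their difference $\Delta$ satisfies ${\rm Re}(\Delta\,d\xi)=0$ and $d\mu_I=|\Delta\,d\xi|/2\pi$.*

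By (3.4), the quasi-momenta are permuted across each arc modulo $2\pi$, which is the finite-gap equation. The arcs with $J\ne J'$ are the cuts. Those with $J=J'$ are vertical and have integer density: they are the condensates of [3, 9].

Theorem 1 is proved in Section 4, and Theorem 2 in Section 5. As an illustration, one iteration of equation (4.10) below gives

$$h(\alpha)=\sum_\omega\omega^2\alpha_\omega(1-\alpha_\omega)-\sum_{\omega\ne\omega'}(1+\delta_{aa'})\,\omega\omega'\alpha_\omega\alpha_{\omega'}+O\Big(\big(\textstyle\sum\omega^2|\alpha_\omega|\big)^3\Big).$$

Here the second sum is over ordered pairs, and $a,a'$ are the colours of $\omega,\omega'$. The linear term describes free spin waves. At macroscopic filling, all the other terms are of the same order in $L$.

## 4 Bethe roots of the low-lying states

### 4.1 Three tools

The first tool bounds the transfer matrices in terms of the energy. Put $\mathcal E=LE$. Let $e'_k$ be the elementary symmetric functions of $x_1,\dots,x_{K-1}$.

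**Proposition 1.** *Every eigenstate has a vacuum for which $M\le C\sqrt{\mathcal E}\,L$ and*

$$S_k:=\frac{T_k}{b}=e'_{k-1}+\frac{e'_k}{b}+\epsilon_k,\qquad|\epsilon_k(u)|\le C\sqrt{\mathcal E}\,\max\Big(1,\Big|\frac{u-ik}{u+i}\Big|\Big)^L . \tag{4.1}$$

*Moreover $\epsilon_0=\epsilon_K=0$.*

The proof is in Appendix A. The second tool, proved in Appendix B, describes the zeros of solutions when the coefficients vary slowly.

**Proposition 2.** *Consider a sequence of equations $\sum_{k=0}^K(-1)^kT_k(u)f(u-ik)=0$ with $T_0=1$, together with points $u_*$ and scales $R\to\infty$. Suppose that the functions $T_k(u_*+R\xi)$ are holomorphic and converge uniformly near $\xi=0$. Suppose that the limiting characteristic polynomial has simple nonzero roots $e^{ip_j(\xi)}$ there, and that the products $e^{ip_J(0)}$, $|J|=l$, are distinct.*

*Let $F$ be the Casoratian of $l$ holomorphic solutions. Assume that $R^{-1}\log|F(u_*+R\xi)|$, after adding constants, converges in $L^1_{\rm loc}$ to a subharmonic function $U\not\equiv-\infty$. Then, near $\xi=0$, $U$ is the maximum of finitely many functions*

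$${\rm Re}\int(p_J+2\pi n)\,d\xi+{\rm const},\qquad |J|=l,\ n\in\mathbb Z.$$

*In this neighbourhood, the rescaled zeros of $F$ do not accumulate at points near which $U$ is harmonic.*

The third tool says that an extreme root must lie near a resonance.

**Lemma 1.** *For every $C_0\ge1$ there are $\delta,d_0>0$ for which the following situation is impossible. A polynomial $q$ has a root $w$, and a unit vector $e$ satisfies ${\rm Re}\,\bar e(w-w_j)\ge0$ for all roots $w_j$. For $u=w+de$ with $d_0\le d\le d_1$,*

$$\sum_{k=0}^KA_k(u)\,q(u-ik)=0,\qquad|A_k|\le C_0,\qquad\Big|\sum A_k\Big|\le\delta,\qquad\Big|\sum kA_k\Big|\ge1/C_0 .$$

*Finally, $|q'/q|\le\delta$ at $d=d_1$. The same is true with the shifts $+ik$.*

*Proof.* Let $\Gamma=q'/q$. Since ${\rm Re}\,\bar e(u-w_j)\ge d$,

$$|\Gamma|\ge{\rm Re}(e\Gamma)\ge d\sum_j|u-w_j|^{-2}\ge1/d. \tag{4.2}$$

For $d\ge2K$ this gives $q(u-ik)/q(u)=\exp(-ik\Gamma+O(|\Gamma|/d))$. As long as $|\Gamma|\le1$, the equation implies

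$$|\Gamma|/C_0\le\delta+C_1(|\Gamma|^2+|\Gamma|/d),$$

where $C_1$ depends only on $C_0$ and $K$. Take $d_0=\max(2K,4C_0C_1)$. Then $|\Gamma|\le1/d_0$ implies $|\Gamma|\le2C_0\delta$.

Choose $2C_0\delta<1/d_0$. By continuity, $|\Gamma|\le2C_0\delta$ persists from $d_1$ down to $d_0$. This contradicts (4.2). ∎

We also use an elementary bound. If $z_j=L/w_j$ and $|z|,|z_j|,|z-z_j|\ge c$, then

$$\frac1{|u-w_j|}=\frac{|z||z_j|}{L|z-z_j|}\le\frac CL\min(|z|^2,|z_j|^2). \tag{4.3}$$

Thus $N_\omega$ roots near each mode contribute $O(\eta)$ to $\sum_j|u-w_j|^{-1}$, provided $z$ stays at a fixed distance from them. An occupied disc has radius at least $c/\eta$. On it, a bounded shift of $u$ changes $z$ by $O(\eta)$, and $b=e^{iz}(1+O(\eta))$.

### 4.2 Existence and uniqueness

We deform the step of the difference equation. For $0\le\hbar\le1$, replace $i$ by $i\hbar$ in $\tau$ and in the shifts in (2.4) and (2.5), keeping the $x_a$ fixed. Define $y_K=b(u)W(u-i\hbar)/W(u)$ with the *undeformed* function $b$. For $\hbar>0$, formula (2.5) then attaches an operator $\mathcal D$ to any tuple $(Q_1,\dots,Q_{K-1})$. It does not depend on the order of the first $K-1$ colours.

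Call a tuple *admissible* if all its roots lie in the closed discs $\overline{D_\omega(r)}$, with $N_\omega$ roots in total in each, and $\eta(N)$ is small. Outside the discs $D_\omega(3r/2)$, the bound (4.3) gives

$$Q_I=(1+O(\eta))\prod_{a\in I}Q_a,\qquad y_k=x_{a_k}+O(\eta)\ \ (k<K),\qquad y_K=b\,(1+O(\eta)). \tag{4.4}$$

By Rouché's theorem, $Q_I$ and $\prod_{a\in I}Q_a$ have the same number of roots in each $D_\omega(3r/2)$. This reduces the last assertion of Theorem 1(a) to the first.

**Lemma 2.** *Let $\hbar>0$ and let the tuple be admissible. If the coefficients of $\mathcal D$ are holomorphic in the occupied discs $D_\omega(3r)$, then every root of $Q_a$ lies in a disc $D_\omega(r/2)$ of colour $a$.*

*Proof.* By (4.4), on the boundary of $D_\omega(3r)$ the coefficients $T_k$ are within $O(\eta)$ of the elementary symmetric functions of $x_1,\dots,x_{K-1},e^{iz}$. By the maximum principle the same holds inside.

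Let $q$ be the factor of $Q_a$ whose roots lie in this disc. The remaining factor changes by a ratio $1+O(\eta)$ under bounded shifts. Hence $\sum_kA_kq(u-i\hbar k)=0$, where

$$\sum_kA_k=O(\eta),\qquad\sum_kkA_k=-\Big(1-\frac{e^{iz}}{x_a}\Big)\prod_{a'<K,\ a'\ne a}\Big(1-\frac{x_{a'}}{x_a}\Big)+O(\eta).$$

The second sum is bounded away from zero, unless $\omega$ has colour $a$ and $|z-\omega|<r/2$.

Take a root $w$ of $q$ maximizing $|L/w-\omega|=r_1$. Follow the outward normal to the disc $\overline{D_\omega(r_1)}$ at $w$, up to the boundary of $D_\omega(2r)$; if $r_1=0$, take any direction. This segment has length at least $c/\eta$, and $q'/q=O(\eta)$ at its end. If the conclusion failed, Lemma 1 in the variable $u/\hbar$ would give a contradiction. ∎

Now fix $N$. Let $\mathcal U\subset\mathbb C^M$ be the bounded open set of tuples with $Q_a=\prod_{\omega\text{ of colour }a}q_\omega$, where $q_\omega$ is monic of degree $N_\omega$ and has its roots in $D_\omega(r)$. Let $W_\omega$ be the monic factor of $W$ with roots in $D_\omega(3r/2)$.

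For an occupied mode $\omega$ of colour $a$, put $I=\{1,\dots,K-1\}\setminus\{a\}$ and impose the Bethe equation

$$x_aQ_I(u-i\hbar)W(u+i\hbar)+b(u)Q_I(u)W(u-i\hbar)\equiv0\pmod{W_\omega}. \tag{4.5}$$

Choose a nesting path ending with $a,K$. Then (4.5) says that $y_K+y_{K-1}$ is holomorphic in $D_\omega(3r)$. The functions $y_1,\dots,y_{K-2}$ are holomorphic there in any case, and so is

$$y_K(u)\,y_{K-1}(u-i\hbar)=x_ab(u)\,Q_I(u-2i\hbar)/Q_I(u-i\hbar).$$

Therefore (4.5) is equivalent to the holomorphy of $\mathcal D$ in the disc. At $\hbar=1$ it holds for every eigenstate whose tuple lies in $\mathcal U$.

The remainders in (4.5) vanish at $\hbar=0$. Dividing them by $\hbar$, we get a map $\Phi_\hbar$ to $\mathbb C^M$ which is holomorphic near $\overline{\mathcal U}$ and continuous in $\hbar\in[0,1]$. By Lemma 2, it has no zero on $\partial\mathcal U$ for $\hbar>0$.

At $\hbar=0$ the equations become $(x_a-b)\,q_\omega'\equiv0\pmod{q_\omega}$, up to invertible factors. The function $x_a-b$ has a single, simple zero $w_\omega$ in the disc, and it lies in $D_\omega(r/2)$. So the only solution is $q_\omega=(u-w_\omega)^{N_\omega}$. It is nondegenerate, because the linearized equation multiplies $(u-w_\omega)^k$ by $k-N_\omega$ for $k<N_\omega$.

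Consequently $\Phi_1$ has degree one on $\mathcal U$. Its zero set is compact and analytic, hence finite, and isolated zeros of a holomorphic map have positive multiplicity. Thus there is exactly one solution at $\hbar=1$.

It remains to construct $Q_K$. First, $W(u)$ and $W(u+i)$ are coprime. Indeed, if $w$ and $w+i$ were both roots, (4.5) would make $w-i$ a root, and so on indefinitely.

Consider the linear map $Q_K\mapsto P=Q_{1\dots K}$ on all polynomials. It raises degrees by exactly $M$, so it is injective and its image has codimension $M$. The QQ-relation reads

$$(x_a-1)\,P(u)Q_I(u-i)=x_aW(u)Q_{I,K}(u-i)-W(u-i)Q_{I,K}(u).$$

Using it at $u$ and at $u+i$, we see that every $P$ in the image satisfies

$$x_aQ_I(u-i)W(u+i)P(u)+Q_I(u)W(u-i)P(u+i)\equiv0\pmod{W_\omega}.$$

Together these are $M$ linear conditions. They are independent, since by coprimality we may take $P\equiv0$ modulo $W(u-i)$ and prescribe $P$ modulo $W(u)$ freely. Hence they characterize the image.

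By (4.5), $P=u^L$ satisfies them. So there is a unique $Q_K$ with $Q_{1\dots K}=u^L$, and Theorem 1(a) follows.

### 4.3 Completeness at the first level of nesting

Take an eigenstate with small $\mathcal E$, and the vacuum given by Proposition 1. We show that the roots of $W$ lie near the modes.

The function $W(u)/(u+i)^L$ is annihilated by the adjoint of $1-y_K\tau$, and hence by the adjoint of $\mathcal D$. This gives

$$\sum_{k=0}^K(-1)^kS_k(u+ik)\frac{W(u+ik)}{(u+ik)^L}=0. \tag{4.6}$$

Put $V(u)=(W(u)-W(u+i))/(u+i)^L$. By (4.1), equation (4.6) becomes

$$\sum_{k=0}^{K-1}(-1)^ke'_kV(u+ik)=-\sum_{k=1}^{K-1}(-1)^k\epsilon_k(u+ik)\frac{W(u+ik)}{(u+ik)^L}. \tag{4.7}$$

**Large roots.** Let $c_0$ be a small constant. For $|u|\ge L/c_0$, multiply (4.6) by $(u+i)^L$. The resulting coefficients $A_k$ of $W(u+ik)$ are bounded, and

$$\sum A_k=O(\sqrt{\mathcal E}),\qquad\sum kA_k=-\prod_{a<K}(1-x_a)+O(c_0+\sqrt{\mathcal E}).$$

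Apply Lemma 1 to a root of largest modulus. It shows that all roots of $W$ satisfy $|w|\le L/c_0$. Since $M\le C\sqrt{\mathcal E}L$, we obtain

$$W(u)/W(u+i)=1+O(\sqrt{\mathcal E})\qquad\text{for }|u|\ge2L/c_0. \tag{4.8}$$

**Roots away from the real axis, and small roots.** Let $0<\gamma<c_0/10$. The set $\mathcal A=\{|b|\ge e^\gamma\}$ is a disc. Its upper semicircle lies above the line ${\rm Im}\,u=L/3\gamma$. We claim that, if $\mathcal E\le c\gamma^4$,

$$W(u)\ne0\qquad\text{whenever}\quad{\rm Im}\,u\ge-\tfrac12\quad\text{and}\quad u+i\in\mathcal A .$$

Put $u_n=u+in$, and let $n_0\ge1$ be the last index with $u_{n_0}\in\mathcal A$. Define

$$v_n=\frac{W(u_n)}{W(u_{n+1})}-1,\qquad \beta_n=\frac{|W(u_n)|}{|u_n|^L},$$

so that $|V(u_n)|=|v_n|\beta_{n+1}$. By (4.8), $v_n=O(\sqrt{\mathcal E})$ for $n\ge n_0$. We prove $|v_n|\le\gamma/4$ for all $n\ge0$ by descending induction.

At the points $u_n$, $n\ge0$, the functions $\epsilon_k$ in (4.7) are $O(\sqrt{\mathcal E})$, because the maximum in (4.1) equals one. The series $\prod_{a<K}(1-x_at)^{-1}$ has bounded coefficients, because the $x_a$ are distinct and unimodular. Solving (4.7) downwards from $n_0$ therefore gives

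$$|v_n|\,\beta_{n+1}\le C\sqrt{\mathcal E}\sum_{j=n+1}^{n_0+K}\beta_j .$$

For $n<j\le n_0$ the induction hypothesis gives

$$\beta_{j+1}/\beta_j=|1+v_j|^{-1}|b(u_j)|^{-1}\le e^{-\gamma/2}.$$

The remaining ratios are bounded. Hence $|v_n|\le C\sqrt{\mathcal E}/\gamma\le\gamma/4$, and the claim follows.

A root with ${\rm Im}\,w\ge-1/2$ thus has $|b(w+i)|<e^\gamma$. This implies $L(2\,{\rm Im}\,w+3)<3\gamma|w+i|^2$. Using the reflection symmetry of the roots, we conclude that all $z_j=L/w_j$ satisfy

$$|z_j|\ge c_0,\qquad|{\rm Im}\,z_j|\le C\gamma,\qquad|z_j|^2\le C\gamma L .$$

We may let $\gamma\to0$ as $\mathcal E\to0$. In particular, each term of (2.6) has real part at least $|z_j|^2/4L^2$. Therefore

$$\sum_j|z_j|^2\le4\mathcal EL. \tag{4.9}$$

**Roots between the modes.** Suppose that a sequence of eigenstates with $\mathcal E\to0$ has roots $w$ with ${\rm dist}(L/w,\mathfrak M)\ge r/4$. Put $u_*={\rm Re}\,w$, $z_*=L/u_*$ and $R=u_*^2/L$. The preceding bounds give

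$$R\to\infty,\qquad z_*-L/w\to0,\qquad (w-u_*)/R\to0.$$

At $u=u_*+R\xi$ we have $z-z_*=-\xi/(1+\xi/z_*)$. On a small fixed disc in $\xi$, the last factor in (4.1) is bounded and $b=e^{iz}(1+O(1/R))$. Along a subsequence, the coefficients of $\mathcal D$ therefore converge. The limiting characteristic roots are $x_1,\dots,x_{K-1}$ and $\lim e^{iz}$. They are distinct at $\xi=0$, and so are their products of $K-1$ factors.

By (4.9), only $O(\mathcal ER)=o(R)$ roots have $|z_j-z_*|\le r$. By (4.3), the other roots contribute $O(\mathcal E)$ to $W'/W$ on our disc. Hence $R^{-1}\log|W|$ tends to zero in $L^1_{\rm loc}$, after adding constants.

Proposition 2 with $l=K-1$ now forbids zeros of $W$ from approaching $\xi=0$. This is a contradiction.

So, for small $\mathcal E$, all roots of $W$ lie in the discs $D_\omega(r/4)$. Let $N_\omega$ be the number in each. By (4.9), $\eta(N)\le C\mathcal E$.

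### 4.4 Completeness at the next levels of nesting

Keep this $W$ fixed. For $0\le\hbar\le1$, consider all tuples $(Q_1,\dots,Q_{K-1})$ of the given degrees whose deformed determinant $Q_{1\dots K-1}$ equals $W$.

The map from $(\hbar,Q_1,\dots,Q_{K-1})$ to $(\hbar,Q_{1\dots K-1})$ is weighted homogeneous. At $\hbar=0$ it is multiplication of monic polynomials, so the fibre over $(0,u^M)$ is a single point. The map is therefore finite, and the number of solutions, counted with multiplicity, does not depend on $\hbar$.

Let $\mathcal V$ be the open set of tuples having $N_\omega$ roots in total in each $D_\omega(r)$. At $\hbar=0$ all solutions lie in $\mathcal V$. We check that none lies on $\partial\mathcal V$ for $\hbar>0$.

Apply the theorem of [10] to $gl(K-1)$. The coefficients of $(1-y_{K-1}\tau)\cdots(1-y_1\tau)$ are, up to sign, eigenvalues of the operators

$${\rm tr}\;\pi_k(g')\prod_{j=1}^M\Big(1+\frac{i\hbar X_j}{u-w_j}\Big),\qquad g'={\rm diag}(x_1,\dots,x_{K-1}),$$

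where the $w_j$ are the roots of $W$. By (4.3), these operators are within $O(\eta)$ of $e'_k$ in norm outside the discs $D_\omega(r/2)$.

Now repeat the use of Lemma 1 in the proof of Lemma 2. This time $\sum kA_k=-\prod_{a'\ne a}(1-x_{a'}/x_a)+O(\eta)$ is always bounded away from zero. Hence no root lies on the boundary of any $D_\omega(r)$.

By constancy of the degree, all solutions at $\hbar=1$ lie in $\mathcal V$. In particular, the tuple of our eigenstate is admissible. Its transfer matrices are holomorphic away from $u=0$. By Lemma 2 the tuple lies in $\mathcal U$, so the state is $\psi_N$.

The vacuum is unique, since it is the colour of more than half of the spins. This proves Theorem 1(b).

### 4.5 Finite-gap equations and the energy

Put $\zeta=z-\omega$. Let $\Pi_-$ be the projection onto negative powers of $\zeta$ on the circle $|\zeta|=2r$. On this circle we use the $\ell^1$ norm of Fourier coefficients. It is a Banach algebra norm, $\Pi_-$ has norm one in it, and it is controlled by the supremum on any fixed surrounding annulus.

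We have $\mathcal X_\omega=\Lambda_\omega+2z^2m_\omega$, with $\Lambda_\omega$ holomorphic in the disc. Thus (3.1) requires $\Pi_-[m_\omega(\Lambda_\omega+z^2m_\omega)]=0$. Together with $m_{\omega,0}=\alpha_\omega$, this is

$$m_\omega=\frac{\alpha_\omega}{\zeta}+\mathcal B(m,m)_\omega,\qquad\mathcal B(m,\tilde m)_\omega=\frac1\zeta\,\Pi_-\big[m_\omega(\tilde G+\tilde G_a+z^2\tilde m_\omega)\big]. \tag{4.10}$$

Write

$$G_{\omega'}=-z\big[\omega'm_{\omega'}+\big((z-\omega')m_{\omega'}-m_{\omega',0}\big)\big].$$

It follows that the norm of $G_{\omega'}$ on the circle around $\omega$ is at most $C|\omega'|\min(|\omega|,|\omega'|)\|m_{\omega'}\|$. Consequently

$$\|\mathcal B(m,\tilde m)_\omega\|\le C\|m_\omega\|\min\big(\|\tilde m\|_2,\ |\omega|\,\|\tilde m\|_1\big). \tag{4.11}$$

On a small ball of the norm $\|\cdot\|_2$, the right side of (4.10) is therefore a contraction, both for $\|\cdot\|_2$ and for $\|\cdot\|_1$. This gives the unique analytic solution $m(\alpha)$.

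For the eigenstate $\psi_N$ put $\alpha=N/L$ and

$$m^L_\omega(z)=\frac1L\sum_{q_\omega(L/z_j)=0}\frac1{z-z_j}.$$

The corresponding $G_\omega$ is exactly $q'_\omega/q_\omega$ at $u=L/z$, and $\|m^L\|_2\le2\eta$. We show that $m^L$ almost solves (4.10).

Fix an occupied mode $\omega$ of colour $a$, and put $\kappa=\omega^2/L$. Use the nesting path ending with $a,K$. On the annulus $3r/2\le|\zeta|\le3r$, the bound (4.3) gives $\sum_j|u-w_j|^{-2}=O(\kappa)$. Hence

$$y_{K-1}=e^{ip_a}(1+O(\kappa)),\qquad y_K=e^{ip_K}(1+O(\kappa)),$$

$$\Theta:=\tfrac12(y_K+y_{K-1})\,e^{-i(z+\omega-G+G_a)/2}=\cos(\mathcal X_\omega/2)+O(\kappa).$$

The exponent does not contain $G_\omega$. So $\Theta$ is holomorphic in the disc by (4.5), and it is close to $1$ there by the maximum principle. The function $(2\arccos\Theta)^2$ is then holomorphic in the disc too. On the annulus it equals $\mathcal X_\omega^2+\mathcal R$, with $\mathcal R=O(\kappa)$.

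To improve this estimate, replace $q_\omega$ by $q_\omega^s$. This makes sense on the annulus, since only shift ratios and logarithmic derivatives of $q_\omega$ occur. The remainder $\mathcal R_s$ is holomorphic in $s$, and it is still $O(\kappa)$ for $|s|\le c/(\omega^2\alpha_\omega)$. At $s=0$ all terms are holomorphic in the disc, so $\Pi_-\mathcal R_0=0$. The Schwarz lemma in $s$ gives

$$\Pi_-[\mathcal X_\omega^2]=-\Pi_-[\mathcal R_1-\mathcal R_0]=O(\kappa\,\omega^2\alpha_\omega).$$

Divide by $4z^2$ and project again. We find that $m^L_\omega$ solves (4.10) up to an error of norm $O(\omega^2\alpha_\omega/L)$. By (4.11),

$$\|m^L-m(\alpha)\|_1\le CL^{-2}\sum_\omega|\omega|^3N_\omega. \tag{4.12}$$

It remains to compute the energy. Let $\sigma_n=\sum|w_j|^{-n}$, the sum running over the roots of $Q_1,\dots,Q_{K-1}$. By (2.4), the function $\log W-\sum_a\log Q_a$ is an analytic function of the small quantities $\log(Q_a(u-im)/Q_a(u))$. Its second derivative for $|u|\le1$ is thus $O(\sigma_3+\sigma_2^2)$. This is $O(\sigma_3)$, since $\sigma_2^2\le\sigma_1\sigma_3$. Formula (2.6) becomes

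$$LE_N=\frac1L\sum_jz_j^2+O\Big(L^{-2}\sum_\omega|\omega|^3N_\omega\Big).$$

The first term is the functional (3.2) evaluated at $m^L$. This functional equals $\sum_\omega(\omega^2m_{\omega,0}+2\omega m_{\omega,1}+m_{\omega,2})$. The coefficients $m_{\omega,0}$ of $m^L$ and $m(\alpha)$ agree, so (4.12) yields (3.3). Theorem 1 is proved.

## 5 Condensation for arbitrary eigenstates

We now prove Theorem 2. From (2.1), $\|T_k(L/z)\|\le Ce^{K|z|}$. Along a subsequence the eigenvalues therefore converge to entire functions $\mathcal T_k(z)$, with $\mathcal T_K=e^{iz}\det g$. Appendix C identifies these limits with characters, which is part (a).

The measures $\mu_{I,L}$ have mass at most one, so we may assume that they converge vaguely. Then, after adding constants, $L^{-1}\log|e^{\varphi_Iu}Q_I(u)|$ converges in $L^1_{\rm loc}$ to

$$U_I(\xi)=\varphi_I\,{\rm Re}\,\xi+\int\big(\log|\xi-\xi'|-\log^+|\xi'|\big)\,d\mu_I(\xi').$$

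Let $B$ be the set of $\xi\ne0$ at which some $\Lambda^l\Omega(1/\xi)$ has a repeated eigenvalue. The corresponding discriminants are entire in $z$. They do not vanish at $z=0$, by the assumption on $g$. Hence $B$ is discrete in $\mathbb C\setminus\{0\}$.

The function $e^{\varphi_Iu}Q_I$ is a Casoratian of solutions of $\mathcal Df=0$. So Proposition 2 applies with $R=L$ at every point outside $B\cup\{0\}$. There $U_I$ is locally a maximum of finitely many harmonic functions, with complex derivatives $p_J+2\pi n$.

The measure $\mu_I$ is $1/2\pi$ times the Laplacian of $U_I$. It is therefore supported on the analytic arcs along which the maximizing function changes, and its density is $1/2\pi$ times the jump of the gradient. This proves (d) and the first assertions of (b). The last assertion of (b) is the last assertion of Proposition 2.

Off the arcs and $B\cup\{0\}$, the distance from $u=L\xi$ to all roots is of order $L$. Hence $Q_I(u\pm i)/Q_I(u)\to e^{\pm i\mathcal G_I(\xi)}$ locally uniformly, and $y_k\to e^{i\mathcal P_k}$. The limit of (2.5) is (3.4).

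## 6 Generalization to the periodic Heisenberg chain

The original setting of [3, 6] is $K=2$, $g=1$. Here the eigenstates form $SU(2)$ multiplets. The second main theorem of [10], together with (2.3), identifies the multiplets of spin $L/2-M$ with two-dimensional spaces of polynomials. These spaces have degrees $M$ and $L-M+1$, and Casoratian proportional to $u^L$. Let $W=Q_1$ be the monic polynomial of degree $M\le L/2$ in such a space.

**Theorem 3.** *For $K=2$ and $g=1$, Theorem 1 holds with multiplets in place of eigenstates, with $\mathfrak M=2\pi\mathbb Z\setminus\{0\}$, and with no choice of vacuum. The multiplet labelled by $N$ has spin $L/2-\sum N_\omega$.*

*Proof.* Only two steps of Section 4 change.

The first is the construction of the second polynomial. The map $f\mapsto W(u)f(u-i)-W(u-i)f(u)$ kills $W$ and sends degree $d\ne M$ to degree $d+M-1$. Its image again has codimension $M$, and the rest of Section 4.2 applies.

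The second is the bound on $M$ and on the large roots. Estimate (4.1) holds by Appendix A, where all colours now give the same expression. Put $\epsilon=T_1-1-b$, a polynomial in $z$. The Baxter equation $W(u+i)+bW(u-i)=T_1W(u)$ gives

$$\epsilon=M(L-M+1)\,z^2/L^2+O(z^3)\qquad(z\to0).$$

By (4.1), $\epsilon=O(\sqrt{\mathcal E})$ on $|z|=1$. The Schwarz lemma gives $|\epsilon|\le C\sqrt{\mathcal E}|z|^2$ for $|z|\le1$. In particular $M\le C\sqrt{\mathcal E}L$. For small $\mathcal E$ we may therefore assume that $L$ is large, since otherwise $M=0$.

Suppose that a root $w$ of largest modulus has $|w|>L/c_0$. Move radially outwards from it by a distance $d$, and put $t=|W'/W|/|z|$. By (4.2) and the bound $|1-b|\ge|z|/2$, the Baxter equation gives

$$t\le C\Big(\sqrt{\mathcal E}+t^2+\frac{t}{d|z|}\Big)\qquad\text{when }t\le1,\ d|z|\ge1.$$

The quantity $d|z|$ increases from $0$ to $L$ along the ray, and $t\to M/L$ at infinity. As in Lemma 1, $t\le C\sqrt{\mathcal E}$ persists until $d|z|$ decreases to a large constant $d_0$. At that point (4.2) gives $t\ge1/d_0$, a contradiction.

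Thus (4.8) holds. The remaining arguments are unchanged, and Section 4.4 is not needed. ∎

## 7 Conclusions

Below the energy $\varepsilon_1/L$, the finite-gap description of the $gl(K)$ ferromagnet is complete. Each set of integer fillings gives one exact eigenstate, no other eigenstates occur, and the energies follow the Bohr–Sommerfeld rule (3.3). At all energies, for a generic twist, the macroscopic Q-functions are governed by the characters of a classical monodromy matrix, and their roots can form only cuts and condensates.

Several questions remain open. We have not extended the labelling by occupation numbers to energies $C/L$ with arbitrary $C$, where cuts can collide. Nor have we shown that the spectral curve alone determines the arcs of Theorem 2 in that regime. The untwisted chains with $K>2$ are not covered, because modes of different colours coincide.

It would also be natural to treat the $gl(K|M)$ chains of [2]. There one expects the modes of fermionic colours to have occupation numbers $0$ and $1$.

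## Appendix A. Transfer matrices of a low-energy state

We prove Proposition 1. The cases $k=0,K$ are exact, so let $0<k<K$. Let $\psi$ be a normalized eigenstate, and put

$$\theta=\frac u{u+i},\qquad R_j=\theta+(1-\theta)X_j,\qquad\nu=\max\Big(1,\Big|\frac{u-ik}{u+i}\Big|\Big).$$

Then $\theta^L=1/b$ and $\|R_j\|\le\nu$. Also $|\theta|\le\nu$, because $u$ lies on the segment joining $u+i$ and $u-ik$.

Expand $S_k={\rm tr}\,\pi_k(g)R_L\cdots R_1$ according to the first site at which $X_j$ is chosen:

$$S_k=\theta^Le_k(x)+\sum_{j=1}^L(\theta^{j-1}-\theta^j)F_j,\qquad F_j=\big\langle\psi,\ {\rm tr}\big(\pi_k(g)R_L\cdots R_{j+1}X_j\big)\psi\big\rangle .$$

Let $\Sigma=(1+P_{j,j+1})/2$. We claim that

$$\Sigma\,(R_{j+1}X_j-X_{j+1})\,\Sigma=0 .$$

An operator on ${\rm Sym}^2\mathbb C^K$ is determined by its expectations in the vectors $v\otimes v$, $|v|=1$. In such a vector, $X_j$ and $X_{j+1}$ both have expectation $\varpi=\sum_{p,q}v_p\bar v_q\,\pi_k(e_{pq})$. Their product has expectation $\varpi^2$. Since $\varpi$ is a projector on $\Lambda^k\mathbb C^K$, the claim follows.

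The operator $\Sigma$ commutes with $R_L\cdots R_{j+2}$. Therefore

$$|F_j-F_{j+1}|\le C\nu^{L-j}\,\|(1-P_{j,j+1})\psi\| .$$

By the Cauchy–Schwarz inequality and (2.2), $\sum_{j<L}\|(1-P_{j,j+1})\psi\|\le\sqrt{2LE}$. Summation by parts now gives

$$S_k=\theta^Le_k(x)+(1-\theta^L)F_L+\sum_{j<L}(\theta^j-1)(F_{j+1}-F_j),$$

and the last sum is $O(\nu^L\sqrt{\mathcal E})$.

Since $\psi$ is an eigenvector of the twisted shift, each site has colour $a$ with probability $M_a/L$. Thus

$$F_L=\sum_a\frac{M_a}L\,x_a\,e_{k-1}\big(\{x_{a'}\}_{a'\ne a}\big).$$

Take $k=1$ and $u=0$. Then $\theta=0$, $\nu=1$ and $|S_1|=1$. We obtain $|\sum_ax_aM_a/L|\ge1-C\sqrt{\mathcal E}$.

The $x_a$ are distinct points of the unit circle, so one colour has $M_a/L\ge1-C\sqrt{\mathcal E}$. Take it as the vacuum. Then $F_L=e'_{k-1}+O(\sqrt{\mathcal E})$. Since $e_k(x)=e'_k+e'_{k-1}$, this gives (4.1). ∎

## Appendix B. Local solutions and their zeros

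We prove Proposition 2. We may take $u_*=0$, and we pass to subsequences freely. In this appendix the constants may depend on the limiting equation.

**Summation.** Let $f$ be bounded and holomorphic in the square $\Box_\delta=\{|{\rm Re}\,u|,|{\rm Im}\,u|<\delta R\}$. We construct a holomorphic function $\mathsf Sf$ on $\Box_\delta\cup(\Box_\delta-i)$, depending linearly on $f$, such that

$$\mathsf Sf(u)-\mathsf Sf(u-i)=f(u),\qquad\|\mathsf Sf\|_\infty\le C\delta R\,\|f\|_\infty .$$

Choose a smooth function $\chi({\rm Im}\,u)$ equal to $0$ for ${\rm Im}\,u\le0$ and to $1$ for ${\rm Im}\,u\ge1$. The finite sum

$$f_0(u)=\sum_{n\ge0}(\chi f)(u-in)-\sum_{n\ge1}((1-\chi)f)(u+in)$$

solves the difference equation. Its derivative $\bar\partial f_0$ is $i$-periodic and bounded by $C\|f\|_\infty$. Subtract from $f_0$ the periodic function $\int\coth\pi(u-v)\,\bar\partial f_0(v)\,d^2v$, where the integral is over one period of the strip. The result is $\mathsf Sf$.

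**Approximate solutions.** For $Z(u)=\log(f(u)/f(u-i))$ the equation reads

$$\mathcal F[Z]:=\sum_k(-1)^kT_k(u)\exp\Big(-\sum_{m<k}Z(u-im)\Big)=0 .$$

Let $Z_0(u)$ be the simple root near $ip_j$ of the equation obtained by omitting the shifts. Let $J_0(u)\neq0$ be the derivative of that equation with respect to $Z$ at $Z_0$. We have $Z_0'=O(1/R)$, and so $\mathcal F[Z_0]=O(1/R)$.

Iterate $Z\mapsto Z-\mathcal F[Z]/J_0$. Suppose that two iterates are within $O(1/R)$ of $Z_0$ and differ by $d$. Their images then differ by at most

$$C\max_{m<K}|d(u-im)-d(u)|+C\|d\|_\infty/R .$$

By Cauchy's estimate this is at most $\|d\|_\infty/2$, once the radius of the disc is reduced by a large fixed constant. We can afford $cR$ such steps. We obtain $Z_j=Z_0+O(1/R)$ with $\mathcal F[Z_j]=O(e^{-cR})$, on a disc of radius $cR$.

**Exact solutions.** Put $\tilde\psi_j=\exp\mathsf SZ_j$ on $\Box_{2\delta}$. Then $|\tilde\psi_j|^{\pm1}\le e^{C\delta R}$. The Casorati matrix $\tilde\Psi$ of these functions is the product of a boundedly invertible matrix, close to a Vandermonde matrix, and ${\rm diag}(\tilde\psi_j)$.

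Write the equation as a first order system $\Psi(u)=A(u)\Psi(u-i)$. For small $\delta$ we have, on $\Box_\delta$,

$$A(u)\tilde\Psi(u-i)=\tilde\Psi(u)(1+\mathcal R(u)),\qquad\mathcal R=O(e^{-cR/2}).$$

The equation $\mathcal Y=1+\mathsf S\big(\mathcal R\,\mathcal Y(\cdot-i)\big)$ is solved by a Neumann series, and $\tilde\Psi\mathcal Y$ is an exact fundamental matrix. For small $\delta$ this gives exact solutions $\psi_j=\tilde\psi_j(1+o(1))$. They satisfy $\psi_j(u)/\psi_j(u-i)\to e^{ip_j}$. By Montel's theorem, we may assume that $R^{-1}\log\psi_j(R\xi)$ converges to a primitive of $p_j$.

**Zeros.** Every holomorphic solution is a combination of the $\psi_j$ with $i$-periodic holomorphic coefficients. By the Cauchy–Binet formula,

$$F=\sum_{|J|=l}C_J(u)\Psi_J(u),\qquad C_J(u)=\sum_{n\in\mathbb Z}c_{J,n}e^{2\pi nu}.$$

Here $\Psi_J$ is the Casoratian of the $\psi_j$, $j\in J$. It equals $\prod_{j\in J}\psi_j$ times a factor bounded above and below.

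The ratios $\Psi_J(u+im)/\Psi_J(u)$ tend to $e^{imp_J}$, and the numbers $e^{ip_J}$ are distinct. Inverting a Vandermonde matrix, we get

$$|C_J\Psi_J|(u)\le C\max_{0\le m<\binom Kl}|F(u+im)| .$$

Normalize $F$ by the constants in the hypothesis. Subharmonic functions that converge in $L^1_{\rm loc}$ are locally uniformly bounded above, so the right side is at most $e^{CR}$. It follows that

$$|c_{J,n}|\le e^{CR-2\pi|n|\delta'R}\qquad\text{for some }\delta'>0 .$$

Pass to a subsequence along which all $R^{-1}\log|c_{J,n}|$ converge in $[-\infty,\infty)$. Not all the limits are $-\infty$, since $U\not\equiv-\infty$. Near $\xi=0$, the terms with large $|n|$ are uniformly negligible.

The remaining terms that have finite limits have growth rates

$$H_{J,n}={\rm Re}\int(p_J+2\pi n)\,d\xi+{\rm const}.$$

These finitely many harmonic functions have distinct gradients. Wherever one of them is strictly largest, $F$ equals the corresponding term times $1+o(1)$, and so has no zeros. This happens outside a union of analytic arcs. Hence $U=\max H_{J,n}$.

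Finally, suppose that $U$ is harmonic near a point. It then coincides there with a single $H_{J,n}$. By the maximum principle all the others are strictly smaller, so the zeros do not accumulate at that point. ∎

## Appendix C. The classical field

We prove Theorem 2(a) by a standard mean-field argument. Divide the chain into $n$ consecutive blocks of length $L/n+O(1)$. Let $\rho_s$ be the matrix whose $(p,q)$ entry is the operator $(n/L)\sum_{j\in\text{block }s}e^{(j)}_{qp}$.

For $|z|\le1$ and $L\ge n$, the operator $T_k(L/z)$ differs in norm by $O(1/n)$ from

$${\rm tr}\;\pi_k(g)\Big(1+\frac{iz}n\pi_k(\rho_n)\Big)\cdots\Big(1+\frac{iz}n\pi_k(\rho_1)\Big). \tag{C.1}$$

Here $\pi_k(\rho_s)$ denotes the action of the Lie algebra.

The entries of the $\rho_s$ are bounded, and their commutators are $O(n/L)$. Fix $n$. Along a further subsequence, the expectations of polynomials in these entries converge to the moments of a probability measure. Each $v^\dagger\rho_sv$ is a positive operator and ${\rm tr}\,\rho_s\to1$. So this measure is supported on $n$-tuples of density matrices.

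Our states are eigenvectors. Hence the mean square distance between (C.1) and $\mathcal T_k(z)$ under this measure is $O(1/n^2)$. Sum over $k$ and integrate over $|z|\le1$. We find a step function $\rho^{(n)}$ whose monodromy has characters within $O(1/n)$ of the $\mathcal T_k$ in $L^2(|z|\le1)$.

Let $\rho$ be a weak-$*$ limit point of the $\rho^{(n)}$. The iterated integrals in the series for $Y(1)$ are continuous under bounded weak-$*$ convergence. Therefore $\mathcal T_k(z)={\rm tr}\,\Lambda^k\Omega(z)$ for $|z|\le1$, and for all $z$ by analyticity. ∎

## References

1. V. Kazakov, P. Vieira, From characters to quantum (super)spin chains via fusion, JHEP 0810 (2008) 050.
2. V. Kazakov, S. Leurent, Z. Tsuboi, Baxter's Q-operators and operatorial Bäcklund flow for quantum (super)-spin chains, arXiv:1010.4022.
3. B. Sutherland, Low-lying eigenstates of the one-dimensional Heisenberg ferromagnet for any magnetization and momentum, Phys. Rev. Lett. 74 (1995) 816.
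4. A. Dhar, B. S. Shastry, Bloch walls and macroscopic string states in Bethe's solution of the Heisenberg ferromagnetic linear chain, arXiv:cond-mat/0005397.
5. N. Beisert, J. Minahan, M. Staudacher, K. Zarembo, Stringing spins and spinning strings, JHEP 0309 (2003) 010.
6. V. Kazakov, A. Marshakov, J. Minahan, K. Zarembo, Classical/quantum integrability in AdS/CFT, JHEP 0405 (2004) 024.
7. N. Beisert, V. Kazakov, K. Sakai, K. Zarembo, Complete spectrum of long operators in $\mathcal N=4$ SYM at one loop, JHEP 0507 (2005) 030.
8. N. Gromov, P. Vieira, Complete 1-loop test of AdS/CFT, arXiv:0709.3487.
9. T. Bargheer, N. Beisert, N. Gromov, Quantum stability for the Heisenberg ferromagnet, arXiv:0804.0324.
10. E. Mukhin, V. Tarasov, A. Varchenko, Spaces of quasi-exponentials and representations of the Yangian $Y(\mathfrak{gl}_N)$, J. Phys. A 47 (2014) 375201, arXiv:1303.1578.
11. D. Chernyak, S. Leurent, D. Volin, Completeness of Wronskian Bethe equations for rational $\mathfrak{gl}_{m|n}$ spin chains, Commun. Math. Phys. 391 (2022) 969.
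12. K. K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, arXiv:1508.05741.
13. M. Napiórkowski, R. Seiringer, Free energy asymptotics of the quantum Heisenberg spin chain, Lett. Math. Phys. 111 (2021) 31.
14. M. Kwaśnicki, M. Napiórkowski, S. Petrat, M. Pietruszka, Dynamics of low energy wave packets in the one-dimensional quantum Heisenberg ferromagnet, arXiv:2610.17883.
15. N. Gromov, V. Kazakov, Double scaling and finite size corrections in $sl(2)$ spin chain, arXiv:hep-th/0510194.
16. T. Bergkvist, H. Rullgård, On polynomial eigenfunctions for a class of differential operators, Math. Res. Lett. 9 (2002) 153.
17. V. Buslaev, A. Fedotov, The complex WKB method for the Harper equation, St. Petersburg Math. J. 6 (1995) 495; A. Fedotov, F. Klopp, The complex WKB method for difference equations and Airy functions, arXiv:1810.04918.
18. A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, J. Appl. Math. Mech. 48 (1984) 133.
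19. E. Mukhin, V. Tarasov, A. Varchenko, Reality property of discrete Wronski map with imaginary step, Lett. Math. Phys. 100 (2012) 151.
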